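# Purity for torsors: the Antieau–Williams conjecture and the sharp dimension for $\mathrm{PGL}_p$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Reductive groups are connected, and varieties are geometrically integral. Let $G$ be a reductive group over a field $k$, and let $X$ be a smooth $k$-variety. A $G$-torsor over $k(X)$ is *unramified* if it extends to $\mathcal O_{X,x}$ for every point $x$ of codimension one. *Purity holds for $G$ on $X$* if every unramified torsor extends to $X$. This is trivially true when $G$ is *special*, that is, when all $G$-torsors over all field extensions of $k$ are trivial.

**Previous results.** Colliot-Thélène and Sansuc asked whether purity always holds. They proved it for $\dim X\le2$ and for groups of multiplicative type [CTS, §6]. Antieau and Williams disproved it for $\mathrm{PGL}_2$ in dimension $6$ [AW1]. They then disproved it for $\mathrm{PGL}_p$, with $p$ prime, on a smooth affine complex variety of dimension $2p+2$ [AW2].

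They conjectured that purity fails, on some smooth affine variety, for every non-special semisimple group [AW2, Conjecture 1.2]. Elmanto, Kulkarni and Wendt [EKW] record both this conjecture and purity in dimensions $3,4,5$ as open. I know of no later progress on either question.

**New results.** The first theorem proves the conjecture over every field, including for non-split groups.

**Theorem A.** *Let $k$ be any field and $G$ a reductive $k$-group. Suppose that $G$ is semisimple and not special, or that $G_{\bar k}$ is not special. Then purity fails for $G$ on some smooth affine $k$-variety.*

The second lowers $2p+2$ to $p+2$ for affine varieties, and to the optimal value $p+1$ for projective varieties.

**Theorem B.** *Let $n=2$, or let $n>1$ be a power of an odd prime.*

1. *Purity fails for $\mathrm{PGL}_n$ on a smooth projective complex variety of dimension $n+1$. For $n=2$ one can take an abelian threefold.*
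2. *It fails on a smooth affine complex variety of dimension $n+2$.*
3. *It holds on every smooth quasi-projective complex variety of dimension at most $n$.*

In particular, the bound $\dim X\le 2$ of Colliot-Thélène and Sansuc is sharp. Part (3) is a standard general-position argument, valid for all $n$. I do not decide whether affine complex examples of dimension $n+1$ exist.

Sections 2–4 prove Theorem A. Sections 5–8 are independent of them and prove Theorem B. We use two known facts about a reductive group scheme $\mathcal G$ over a regular local ring $R$ containing a field.

**(F1)** Generically isomorphic $\mathcal G$-torsors are isomorphic [FP, Pa].

**(F2)** If $R$ is a discrete valuation ring and the closed fibre of $\mathcal G$ contains no $\mathbb G_m$, then every generic section of a $\mathcal G$-torsor extends over $R$. Indeed, the torsor is trivial by (F1), and $\mathcal G(\widehat R)=\mathcal G(\operatorname{Frac}\widehat R)$ by Bruhat–Tits theory (see [Gu]).

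## 2. A subgroup $\mu_p$ lying in no split torus

Let $G$ be as in Theorem A, and let $H$ be its derived group. A field is *$p$-special* if all its finite extensions have $p$-power degree. Every field has a *$p$-special closure*: a $p$-special algebraic extension whose finite subextensions have degree prime to $p$ [EKM, §101].

**Lemma 1.** *There are a prime $p$, a $p$-special field $F\supset k$ and an $H$-torsor $\mathcal T_0$ over $F$ with the following property. If $H'\subset G'$ are the twists of $H_F\subset G_F$ by $\mathcal T_0$, then some homomorphism $\rho:\mu_p\to H'$ does not extend to a cocharacter $\mathbb G_m\to G'$ over $F$.*

*Proof.* **Case 1: $H_{\bar k}$ is not simply connected.** Let $X_*\supset Q^\vee$ be the cocharacter and coroot lattices of a maximal torus of $G_{\bar k}$. Then $X_*/Q^\vee$ has an element of some prime order $p$.

In the extended affine Weyl group, the stabilizer of an alcove maps isomorphically onto $X_*/Q^\vee$. So there is a transformation $x\mapsto wx+\nu$ of order $p$, with $w$ in the Weyl group and $\nu\in X_*\smallsetminus Q^\vee$. Thus $w^p=1$ and $\sum_{i=0}^{p-1}w^i\nu=0$. The element $\lambda=\sum_{i=0}^{p-1} i\,w^i\nu$ is a cocharacter of $H$, and
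$$(w-1)\lambda=p\nu .$$

Lift $w$ to an element $\dot w\in H(\bar k)$ of $p$-power order, using Tits's finite extension of the Weyl group. Choose a $p$-special field $F\supset\bar k$ whose Galois group surjects onto $\langle\dot w\rangle$. This surjection defines $\mathcal T_0$. The Galois group acts on the cocharacters of the twisted maximal torus through $\langle w\rangle$. Hence $\rho=\lambda|_{\mu_p}$ is defined over $F$.

Choose a sublattice $\Lambda\subset X_*$ of finite index that contains $Q^\vee$ but not $\nu$. It defines a central isogeny $\widetilde G'\to G'$. If $\rho$ extended to a cocharacter, a positive multiple $e$ of that cocharacter would lift to $\widetilde G'$. Then $\mu_{pe}\to\mu_p\to G'$ would lift over $F$, necessarily into the preimage of the maximal torus. This gives a $w$-invariant element of $\Lambda_{\mathbb Q}/\Lambda$ of the form $\lambda/p+x$, with $x\in X_*$. But $(w-1)(\lambda/p+x)$ lies in $\nu+Q^\vee$, which is disjoint from $\Lambda$.

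**Case 2: $H_{\bar k}$ is simply connected and has a factor not of type $A$ or $C$.** The Dynkin diagram contains $G_2$, $B_3$ or $D_4$. So $G_{\bar k}$ has a Levi subgroup with derived group $G_2$, $\mathrm{Spin}_7$ or $\mathrm{Spin}_8$. Each contains the automorphism group $G_2$ of the split octonions. Each becomes anisotropic when twisted by an octonion division algebra, since the norm form is then anisotropic.

Take $p=2$ and $\mathcal T_0$ trivial. Let $F\supset\bar k$ be a $2$-special field with a quaternion division algebra $D$. The Cayley–Dickson double $D\oplus Du$ with $u^2=1$ is split, and its grading defines $\rho:\mu_2\to G_2\subset H_F$.

Twisting by the $\mu_2$-torsor of square roots of $t$ over $F(t)$ gives the double with $u^2=t$, which is a division algebra. The corresponding twist of $G$ has a non-split Levi subgroup, so it is not split. If $\rho$ extended to $\mathbb G_m$, this twist would be split by Hilbert's Theorem 90.

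**Case 3: the remaining case.** Now $G_{\bar k}$ is special, so by hypothesis $G$ is semisimple. It is simply connected, hence a product of Weil restrictions of absolutely almost simple groups of types $A$ and $C$. One of these is non-split, since $G$ is not special. After a finite extension of $k$, that non-split group is a direct factor, and it suffices to treat it. We use the description of these groups and their torsors in [KMRT, §§26, 29].

*Inner type $A$.* The group is $\mathrm{SL}_1(A)$ with $A$ non-split. Choose $p\mid\operatorname{ind}A$ and pass to a $p$-special closure. There $A=M_r(D)$, with $D$ a division algebra of degree divisible by $p$. Put $\rho(\zeta)=\operatorname{diag}(\zeta,1,\dots,1)$. The $r$ weights of a cocharacter on $D^r$ sum to $0$, whereas those of $\rho$ sum to $1$ modulo $p$.

*Type $C$.* The group is $\mathrm{Sp}(A,\sigma)$ with $A$ non-split. Over a $2$-special closure, twist it to the isometry group of $\langle1,\dots,1\rangle$ over a division algebra with symplectic involution. Put $\rho(\zeta)=\operatorname{diag}(\zeta,1,\dots,1)$.

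*Outer type $A$.* Over the function field of its variety of Borel subgroups, the group is $\mathrm{SU}(h)$, where $h$ is a hermitian form of rank at least $3$ over a quadratic field extension. Adjoin a variable $t$ and twist $h$ to a form $\langle1,t,a,1,\dots,1\rangle$ of the same discriminant. Pass to a $2$-special closure, over which $\langle1,t\rangle$ remains anisotropic. Put $\rho(\zeta)=\operatorname{diag}(\zeta,\zeta,1,\dots,1)$.

In the last two cases, the subspace on which $\rho$ has odd weight is nonzero and anisotropic. But a weight vector of nonzero weight for a cocharacter is isotropic. So $\rho$ does not extend. ∎

## 3. Varieties with few vector bundles of small rank

We embed an approximation to $BH$ in a variety on which the universal torsor stays unramified, but on which vector bundles of small rank cannot detect $BH$. The idea of using rigidity of maps between classifying spaces comes from [AW2, §3.4].

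### Approximations

Let $\Gamma$ be a reductive group. Following Totaro [To], call a smooth affine $\Gamma$-variety $E$ an *$N$-approximation* if:

- $E\to E/\Gamma$ is a torsor;
- $E$ is obtained, by a sequence of equivariant torsors under vector bundles, from an invariant open subset of a representation whose complement has codimension $>N$.

For $\Gamma\subset\mathrm{GL}_r$ and $q\ge N+r$, an example is
$$\mathrm{St}_q=\{(a,b)\in M_{q\times r}\times M_{r\times q}: ba=1\}.$$
Every $\Gamma$-torsor over an affine scheme maps equivariantly to $\mathrm{St}_q$ for all large $q$, because its associated vector bundle is a direct summand of $\mathcal O^q$.

Let $T\subset\Gamma$ be a split torus with character lattice $\widehat T$. By localization and homotopy invariance, $\mathbb Z[\widehat T]\to K_0(E/T)$ is surjective, and $\mathrm{CH}^i(E/T)=\operatorname{Sym}^i\widehat T$ for $i\le N$.

The next lemma is an algebraic counterpart of the rigidity results of Adams and Mahmud [AM].

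**Lemma 2.** *Fix a prime $p$, an integer $m$ and a split torus $T$ of rank $r\geq1$. For infinitely many $N$, let $E_N$ be an $N$-approximation, and let $\xi_N\in K_0(E_N/T)$ have rank $m$ and satisfy $c_i(\xi_N)=0$ for $i>m$. Then there are $\chi_1,\dots,\chi_m\in\widehat T\otimes\mathbb Z_p$ such that, along a subsequence, each $c_i(\xi_N)$ converges $p$-adically to the $i$-th elementary symmetric function of the $\chi_j$.*

*Proof.* By compactness we may assume that $c_i(\xi_N)\to c_i$. Let $v$ be the Gauss valuation on $\mathbb Q_p[u_1,\dots,u_r]=\operatorname{Sym}\widehat T\otimes\mathbb Q_p$, extended to an algebraic closure $\Phi$ of the fraction field. Put $\Lambda=\widehat T\otimes\mathbb Z_p\subset\Phi$. Let $\chi_1,\dots,\chi_m\in\Phi$ be the roots of $x^m-c_1x^{m-1}+\dots\pm c_m$, and define $\chi_{j,N}$ similarly from $\xi_N$.

Write $\xi_N=\sum n_\chi[\chi]$ with $n_\chi\in\mathbb Z$. Newton's identities give $\sum_jP(\chi_{j,N})=\sum n_\chi P(\chi)$ for every $P\in\Phi[x]$ of degree at most $N$. Passing to the limit, we get
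$$v\Big(\sum_jP(\chi_j)\Big)\ge\inf_{a\in\Lambda}v(P(a))\qquad\text{for all }P\in\Phi[x].\tag{1}$$

Suppose $\chi_1\notin\Lambda$. By compactness there is an integer $J\geq0$ with $v(\chi_1-a)\le J$ for all $a\in\Lambda$. For $e>J$, let $P_e=\prod(x-a)$, where $a$ runs over representatives of $\Lambda/p^e\Lambda$. On $\Lambda$ we have
$$v(P_e)\ge\sum_{j=1}^ep^{r(e-j)}.$$
The elements $a\in\Lambda$ with $v(\chi_1-a)>j-1$ are congruent to one another modulo $p^j$. Hence
$$v(P_e(\chi_1))\le\sum_{j=1}^Jp^{r(e-j)}.$$
The difference between these bounds tends to infinity with $e$. Fix a polynomial $R$ that is nonzero at $\chi_1$ and vanishes at every $\chi_j\ne\chi_1$. Then $P=RP_e$ violates (1) for large $e$. ∎

Call the multiset $\{\chi_j\}$ the *limit weights*. They are compatible with pullback along equivariant maps. If $T$ is maximal in $\Gamma$ and the $\xi_N$ come from $E_N/\Gamma$, the multiset is stable under the Weyl group.

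### A dilatation

**Lemma 3.** *Let $Y=\operatorname{Spec}A$ and $Z$ be smooth affine varieties over a field $L$, with $\Omega^1_Z$ free. Let $E\to Z$ be a torsor under a smooth affine group. Let $0\ne f\in A$, and let $\phi:Y_f\to Z$ be a morphism such that $\phi^*E$ is generically trivial. Then there is a smooth affine morphism of varieties $X'\to Y$, with a section $s$, such that:*

1. *$X'_f=Y_f\times Z$, and $s|_{Y_f}=(\mathrm{id},\phi)$;*
2. *for every codimension-one point $x\in X'$ with $f(x)=0$, the pullback of $E$ to the fraction field of the henselization $\mathcal O^h_{X',x}$ is trivial.*

*Proof.* Let $C=\mathcal O(Y_f\times Z)$, and let $I$ be the ideal of the graph of $\phi$. The module $I/I^2=\phi^*\Omega_Z^1$ is free of rank $r=\dim Z$. Choose $A_f$-algebra generators $z_1,\dots,z_a\in I$ of $C$ such that $z_1,\dots,z_r$ give a basis of $I/I^2$ and the others lie in $I^2$. For $i>r$ write $z_i=q_i(z)$, where $q_i$ has no terms of degree below $2$.

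For large $e$, the polynomials $f^{-e}q_i(f^ew)$ lie in $fA[w]$. Define $X''\subset\mathbb A^a_Y$ by
$$w_i=f^{-e}q_i(f^ew)\qquad(i>r).$$
By the Jacobian criterion, $X''\to Y$ is smooth of relative dimension $r$ along $f=0$.

Setting $w_i=z_i/f^e$ embeds $Y_f\times Z$ as a closed subscheme of $X''_f$. Let $X'$ be its closure in $X''$. For dimension reasons, $X'$ agrees with $X''$ near each of its points with $f=0$. So $X'\to Y$ is smooth. The section $w=0$ gives (1).

Put $K=L(Y)$. The torsor $E$ is trivial on an étale neighbourhood of $\phi\in Z(K)$ with trivial residue extension. We may write this neighbourhood as $\{P(t)=0,\ D(t)\ne0\}$, where $P,D\in\mathcal O(Z_K)[t]$, the function $P(0)$ vanishes at $\phi$, and $P'(0)$ and $D(0)$ do not. The coefficients of $P$ and $D$ are polynomials in $z$ over $K$, chosen independently of $e$.

The valuation $v_x$ extends one of the finitely many valuations of $K$ given by the components of $f=0$, and $v_x(z_i)\ge e$. As $e\to\infty$, therefore, $v_x(P(0))\to\infty$, the values $v_x(P'(0))$ and $v_x(D(0))$ become constant, and the valuations of all coefficients stay bounded below. For large $e$, Hensel's lemma gives a root of $P$ so close to $0$ that $D$ does not vanish there. This proves (2). ∎

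### The construction

Fix a finite Galois extension $L/k$ splitting $H$, and a split maximal torus $T\subset H_L$.

**Proposition 4.** *Fix a prime $p$, positive integers $m$ and $q_0$, and an algebraically closed field $\Omega\supset L$. There exist:*

- *an $H$-equivariant vector bundle $E\to\mathrm{St}_q$ with $q\ge q_0$, whose quotient we denote by $Z=E/H$;*
- *a smooth affine $k$-variety $X$, with a dense open subset $X^\circ$;*
- *morphisms $i:Z\to X^\circ$ and $r:X^\circ\to Z$ with $ri=\mathrm{id}$,*

*with the following properties.*

*(a) The generic fibre of $r^*E$ is unramified on $X$.*

*(b) For every vector bundle $\mathcal V$ of rank $m$ on $X_\Omega$ and every $j>0$, the pullback of $c_j(i^*\mathcal V)$ to $E_\Omega/T$ is divisible by $p$.*

*Proof.* For each $N$ we construct data satisfying (a). We then show that (b) holds for some $N$.

**Step 1: a variety over $L$.** Put $d=m+2$. Let $E_1$ be an $N$-approximation for $\mathrm{SL}_d$ of the form $\mathrm{St}_{q'}$. Set
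$$Y=(E_1\times M_{d\times m}\times M_{m\times d})/\mathrm{SL}_d,\qquad f(e,x,y)=\det(yx).$$
The pairs with $yx=1$ form the homogeneous space $\mathrm{SL}_d/\mathrm{SL}_2$. Hence $Y_f\cong B\times\mathrm{GL}_m$, where $B=E_1/\mathrm{SL}_2$. Identify $B$ with $B\times\{1\}$, and fix $y_0\in B(k)$.

Let $\mathrm{SL}_2\to H_L$ be a product of root homomorphisms, one from each almost simple factor. On the diagonal torus $T_2$ it is a cocharacter $\lambda$ of $T$, whose Weyl orbit spans the rational cocharacter space.

Choose $q\ge q_0$ so large that $\mathrm{St}_q$ is an $N$-approximation for $H$ and, over $L$, receives an $\mathrm{SL}_2$-equivariant map from $E_1$. Choose a vector bundle on $\mathrm{St}_q/H$ whose direct sum with the tangent bundle is trivial. Let $Z$ be its total space, and let $E\to Z$ be the pulled-back torsor. Then $\Omega^1_Z$ is free.

Using the zero section, we obtain an equivariant map $E_{1,L}\to E_L$. It induces $\phi:Y_{f,L}\to B_L\to Z_L$. The torsor $\phi^*E$ is induced from $\mathrm{SL}_2$, so it is generically trivial. Lemma 3 gives $X'\to Y_L$ with a section $s$.

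**Step 2: descent to $k$.** Let $S=R_{L/k}(Y_L)$, so that $S_L=\prod_{\sigma\in\operatorname{Gal}(L/k)}Y_L$. Let $U\subset S$ be the open set where $f$ is invertible on every factor. Let $U_\sigma\subset S_L$ be the open set where $f$ is invertible on every factor except possibly the $\sigma$-th. Distinct $U_\sigma$ meet in $U_L$.

Pull $X'$ back to $U_1$ along the projection to the factor $\sigma=1$. Take its Galois conjugates over the other $U_\sigma$, and glue them all along $(U\times Z)_L$. The result is affine over $\bigcup U_\sigma$ and carries a descent datum. It descends to a smooth quasi-affine $k$-variety $X_1\supset U\times Z$.

The boundary of $X_{1,L}$ is a disjoint union of pieces permuted simply transitively by the Galois group. So passing from $k$ to $L$ does not change henselian local rings at boundary points. By Lemma 3(2), $E$ becomes trivial over the fraction field of the henselization at each boundary divisor. Patching with the trivial torsor shows that it is unramified on $X_1$.

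By Jouanolou's device [Jo], there is a torsor $X\to X_1$ under a vector bundle, with $X$ affine. Let $X^\circ$ be the preimage of $U\times Z$, and let $r$ be the projection to $Z$. Since $Z$ is affine, the inclusion of $\{(y_0,\dots,y_0)\}\times Z$ lifts to a map $i:Z\to X^\circ$. Flat pullback preserves unramifiedness, so (a) holds.

**Step 3: rigidity.** Suppose that for every $N$ some bundle $\mathcal V_N$ violates (b). Work over $\Omega$. Pullback identifies the $K$-groups and Chow groups of $X_1$ and $X$. Embed $X'$ in $X_1$ by setting the other factors equal to $y_0$. Then $\mathcal V_N$ gives a class $\xi_N\in K_0(X')$ of rank $m$ with $c_j(\xi_N)=0$ for $j>m$. Apply Lemma 2, along a common subsequence, to its restrictions to $s(Y)$ and to $B\times Z$.

On $Y$, the limit weights are $m$ weights of $\mathrm{SL}_d$, stable under the symmetric group. A nonzero weight has at least $d>m$ conjugates, so they all vanish.

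On $B\times Z$, the limit weights are pairs $(a_j,\chi_j)\in\mathbb Z_p\times(\widehat T\otimes\mathbb Z_p)$. The two restrictions agree on $s(B)$, which is the graph of $\phi|_B$. Pulling back to $E_1/T_2$ gives
$$a_j+\langle\chi_j,\lambda\rangle=0\qquad\text{for all }j.$$
The multiset is stable under $(a,\chi)\mapsto(\pm a,w\chi)$ for $w$ in the Weyl group of $H$. Hence $\langle w\chi_j,\lambda\rangle=0$ for every $w$, and so $\chi_j=0$.

Restricting to $\{y_0\}\times Z$, we find that the positive-degree Chern classes of $i^*\mathcal V_N$ on $E/T$ tend $p$-adically to zero. This contradicts the choice of $\mathcal V_N$. ∎

## 4. Proof of Theorem A

We show that an extension of the torsor in Proposition 4 is incompatible with (b). The argument uses loop torsors, as in the work of Reichstein–Youssin and Gille–Pianzola, and a degree count in the spirit of Rost's degree formula.

**Choices.** Take $p,F,\mathcal T_0,G',\rho$ from Lemma 1. Let $P$ be minimal among the parabolic $F$-subgroups of $G'$ containing the image of $\rho$; possibly $P=G'$. Let $M$ be the quotient of $P/R_u(P)$ by its maximal split central torus $S$. Let $\bar\rho:\mu_p\to M$ be the induced map.

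The centre of $M$ contains no $\mathbb G_m$, and $\bar\rho$ factors through no proper parabolic subgroup. Moreover, $\bar\rho$ is nontrivial. Otherwise $\rho$ would land in $R_u(P)\rtimes S$. Since $\mu_p$ is linearly reductive, $\rho$ would be conjugate into the split torus $S$, and would extend to $\mathbb G_m$.

Choose a faithful representation $V_0$ of $M$. Since $F[G']\to F[P]$ is surjective, $V_0$ is a $P$-subquotient of a representation $V$ of $G'$. Put $m=\dim V$ and
$$W_0=\Big\{\sum_{j=0}^mx_jy_j=1\Big\}\Big/\mu_p ,$$
where $\mu_p$ acts with weight $1$ on the $x_j$ and weight $-1$ on the $y_j$. This smooth affine $F$-variety is an affine bundle over the complement of the zero section in $\mathcal O_{\mathbb P^m}(-p)$. Over every extension of $F$, therefore,
$$\mathrm{CH}^*(W_0)=\mathbb Z[\ell]/(p\ell,\ell^{m+1}),\qquad\ell=c_1(\mathcal O(1)).\tag{2}$$

Twist $\mathcal T_0$ by the tautological $\mu_p$-torsor, acting through $\rho$. This gives an $H$-torsor over $W_0$, which maps equivariantly to $\mathrm{St}_{q_0}$ for some $q_0$. Apply Proposition 4 with these $p,m,q_0$ and with $\Omega=\bar F$. Our torsor over $W_0$ is then $g^*E$ for some $g:W_0\to Z_F$.

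**The assumption.** Suppose purity holds for $G$ on $X$. Then the generic fibre of $r^*E\times^HG$ extends to a $G$-torsor on $X$. Twisting by $\mathcal T_0$ turns it into a $G'$-torsor on $X_F$. Let $Q$ be its pullback to $W_0$ along $ig$. It has two properties.

(i) At every field-valued point of $W_0$, the torsor $Q$ is isomorphic to the torsor induced by $\rho$ from the $\mu_p$-torsor. This follows from (F1) on $X^\circ$.

(ii) The associated vector bundle $Q(V)$ has total Chern class $1$. Indeed, over $\Omega$ the map $\rho$ factors through a maximal torus, so $g$ lifts to $E_\Omega/T$. Now apply Proposition 4(b) and (2).

**An anisotropic family.** Let $F'=F((t_0))\cdots((t_m))$ and $h=\sum t_jx_j^p$. Put
$$W=\mathbb P^m_{F'}\smallsetminus\{h=0\}=\{h=1\}/\mu_p .$$
Map $W$ to $W_0$ by $y_j=t_jx_j^{p-1}$, and pull $Q$ back to $W$. Let $\mathcal R$ be the $M$-torsor on $W$ induced by $\bar\rho$.

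*Claim. Let $K/F'$ be finite of degree prime to $p$. Then every $x\in\mathbb P^m(K)$ lies in $W$, and $\operatorname{Aut}(\mathcal R_x)$ contains no $\mathbb G_m$.*

Extend the henselian valuation $v$ of $F'$, with value group $\mathbb Z^{m+1}$, to $K$. The ramification index and residue degree divide $[K:F']$. So the residue field is $F$, and the value group $\Gamma$ satisfies $\Gamma/p\Gamma=(\mathbb Z/p)^{m+1}$.

The nonzero terms of $h(x)$ have distinct nonzero valuations modulo $p\Gamma$. Hence $h(x)\neq0$, and the $\mu_p$-torsor at $x$ is $K(a^{1/p})$ with $v(a)\notin p\Gamma$. Since $F$ is algebraically closed in $K$, the centre of $\operatorname{Aut}(\mathcal R_x)$ contains no $\mathbb G_m$. It remains to exclude proper parabolic subgroups.

Embed the projective scheme of proper parabolic subgroups of $M$ equivariantly in a projective space. Choose coordinates that are eigenvectors for $\mu_p$. A $K$-point of the twisted scheme has coordinates $u_ja^{n_j/p}$, where $u_j\in K$ and the $n_j$ are the weights. The coordinates of least valuation all have the same weight modulo $p$.

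The reduction of this point is therefore a $\mu_p$-fixed $F$-point. It is a proper parabolic subgroup normalized by the image of $\bar\rho$, and hence containing that image. This is impossible, and the claim follows.

**The contradiction.** The projective $W$-scheme $Q/P$ carries a tautological $P$-torsor. Let $\bar Q$ be the induced $M$-torsor, and put
$$J=\operatorname{Isom}_{Q/P}(\mathcal R,\bar Q).$$
The morphism $J\to W$ is smooth, and it has a rational section by (i).

On $J$, the bundle $Q(V)$ has a filtration by subbundles with $\bar Q(V_0)\cong\mathcal R(V_0)$ as a graded piece. Since $\bar\rho\ne1$, this piece has a direct summand $\mathcal O(a)$ with $p\nmid a$. Thus $c_m(Q(V)\otimes\mathcal O(-a))=0$. By (ii), this says $(-a\ell)^m=0$. As $p\ell=0$, we obtain
$$\ell^m=0\quad\text{in }\mathrm{CH}^m(J).\tag{3}$$

On the other hand, the degree over $F'$ defines a homomorphism $\mathrm{CH}_0(J)\to\mathbb Z/p$. To see this, let $C\subset J$ be an integral curve, and let $c$ be a closed point of degree prime to $p$ on its regular complete model. By the claim, the rational map to $W$ is defined at $c$. It lifts to $Q/P$ by properness. It then lifts to $J$ by the claim and (F2). So every point at infinity of $C$ has degree divisible by $p$, and principal divisors on $C$ have degree zero modulo $p$.

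Let $W'\subset J$ be the closure of a rational section. Choose an $F'$-point of the open set over which $W'\to W$ is an isomorphism. This point is cut out by $m$ hyperplanes, so $\ell^m\cap[W']$ has degree $1$. This contradicts (3) and proves Theorem A. ∎

## 5. A numerical criterion for $\mathrm{PGL}_n$

From now on we work over $\mathbb C$ and identify $\mu_n$ with $\mathbb Z/n$. We use the twisted Chern character of Huybrechts–Stellari [HS], which is applied to indices of Brauer classes in [Ho, HP].

Let $A$ be an abelian variety of dimension $n+1$. Let a finite group $\Delta$ act freely on $A$, and put $X=A/\Delta$. Let $\alpha\in\operatorname{Br}(X)$ be the image of a class in $H^2(X,\mu_n)$ whose pullback to $A$ is the reduction of a class $b\in H^2(A,\mathbb Z)$.

For $v=\sum v_i$ with $v_i\in H^{2i}(A,\mathbb Q)$ and $v_0=n$, define
$$c(v)=\exp\Big(\sum_{i\ge1}(-1)^{i-1}(i-1)!\,v_i\Big),\qquad\varepsilon(v)=\int_Ac(v).$$
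Thus $\varepsilon(v)$ is the number $c_{n+1}$ attached to the Chern character $v$. Since $v_0=n$, the formula for the Chern classes of a twist gives $\varepsilon(e^xv)=\varepsilon(v)$ for $x\in H^2(A,\mathbb Q)$.

Call $\kappa$ *admissible* if $\kappa_0=n$, each $\kappa_i$ is a $\Delta$-invariant rational Hodge class, and $e^{b/n}\kappa$ is integral.

**Lemma 5.** *Suppose that the index of $\alpha$ over $\mathbb C(X)$ divides $n$. Suppose also that there is an integer $M\ge1$ with $\varepsilon(\kappa)\notin M\mathbb Z$ for every admissible $\kappa$. Then purity fails for $\mathrm{PGL}_n$ on $X$, and on an affine open subset of $X\times\mathbb P^1$.*

For the affine example we remove a divisor all of whose curves have divisible degree. This device goes back to Kollár and is used in [AFH].

*Proof.* Put $e=Mn^{2n+2}$. Choose sections $s_0,\dots,s_{n+1}$ of an ample line bundle on $X$ with no common zero. The divisor
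$$D=\Big\{\sum_{j=0}^{n+1}t_0^jt_1^{n+1-j}s_j^{\,e(n+1)!}=0\Big\}\subset X\times\mathbb P^1$$
is ample, so its complement $U$ is affine.

Consider the normalization of a curve in $D$ that dominates $\mathbb P^1$. Take a point over $t_0=0$, with ramification index $a$. Two nonzero terms of the equation have equal valuation there. So $e(n+1)!$ divides $(j-j')a$ for some $j\ne j'$, and hence $e\mid a$. Thus every curve in $D$ has degree over $\mathbb P^1$ divisible by $e$.

The central simple algebra of degree $n$ and class $\alpha$ is unramified on $X$ and on $U$, because its maximal orders at codimension-one points are Azumaya [AW2, §3.2]. Suppose it extends over $X$ or over $U$. In either case we get an $\alpha$-twisted vector bundle of rank $n$ on $U$. Extend it to a twisted coherent sheaf $\mathcal F$ on $X\times\mathbb P^1$, regarded as a sheaf on the $\mu_n$-gerbe.

The gerbe has the same rational cohomology as its base. Let $\kappa$ be the pullback of $\operatorname{ch}(\mathcal F)$ to $A\times\{t\}$. We check that it is admissible.

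- Its components are invariant Hodge classes. Indeed, $\mathcal F$ has a finite resolution by twisted vector bundles, and the $n$-th tensor power of each is an ordinary algebraic bundle.
- Over $A$, the gerbe is topologically a gerbe of $n$-th roots of a line bundle. Replacing its class by the negative if necessary, it carries a topological line bundle of weight $-1$ with $c_1=b/n$. So $e^{b/n}\kappa$ is the Chern character of a class in $K^0_{\rm top}(A)$. Such Chern characters are integral on a torus.

The gerbe becomes trivial on the étale cover $A\xrightarrow{[n]}A\to X$. So $\mathcal F$ pulls back to an ordinary coherent sheaf $\mathcal F'$ on $A\times\mathbb P^1$. The one-cycle $c_{n+1}(\mathcal F')$ has degree $n^{2n+2}\varepsilon(\kappa)$ over $\mathbb P^1$.

Away from the preimage of $D$, the sheaf $\mathcal F'$ is locally free of rank $n$. So this cycle is rationally equivalent to one supported over $D$, and its degree is divisible by $e$. Thus $\varepsilon(\kappa)\in M\mathbb Z$, a contradiction. ∎

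### A common computation

Let $n$ be a power of a prime $p$. In both examples, $H^1(A,\mathbb Z)$ will be a direct sum of lattices of ranks $4$ and $2n-2$. We will have:

- a standard unimodular symplectic element $\omega$ in $\bigwedge^2$ of the second lattice;
- elements $b,\vartheta$ in $\bigwedge^2$ of the first lattice, linearly independent modulo $p$;
- a generator $\eta$ of $\bigwedge^4$ of the first lattice, such that
$$\tfrac12(b+t\vartheta)^2=(1+q_1t+q_2t^2)\,\eta .$$

Put $\theta=\vartheta+n\omega$, and consider classes
$$\kappa=n\sum_{j\ge0}a_j\frac{(\theta/n)^j}{j!},\qquad a_0=1,\quad a_j\in\mathbb Q_p.\tag{4}$$

**Lemma 6.** *Suppose that $e^{b/n}\kappa$ is $p$-integral. Then $a_0,\dots,a_n\in\mathbb Z_p$, and $a_j+q_1a_{j+1}+q_2a_{j+2}\in n\mathbb Z_p$ for $0\le j<n$. Moreover, $\varepsilon(\kappa)/(n-1)!$ lies in $\mathbb Z_p$. Up to sign, it is congruent modulo $p$ to the coefficient of $\eta\,\omega^{n-1}$ in $\frac12\ell_1^2$, where*
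$$\ell_1=\sum_{j=0}^{n-1}(-\omega)^j(a_jb+a_{j+1}\vartheta).$$

*Proof.* Put $C_j=(a_j+q_1a_{j+1}+q_2a_{j+2})/n$. Then
$$e^{b/n}\kappa=\sum_{j=0}^{n-1}\frac{\omega^j}{j!}\big(na_j+a_jb+a_{j+1}\vartheta+C_j\eta\big).$$
By linearity it suffices to check this for $a_j=t^j$, where the left side is $n\,e^{t\omega}e^{(b+t\vartheta)/n}$. The assertions about the $a_j$ follow.

Next, $\log c(e^{b/n}\kappa)=\ell_0+\ell_1+\ell_2$, where
$$\ell_0=-\sum_{j=1}^{n-1}\frac nj\,a_j(-\omega)^j,\qquad \ell_2=-\eta\sum_{j=0}^{n-1}(j+1)C_j(-\omega)^j.$$
Therefore $c(e^{b/n}\kappa)=e^{\ell_0}(1+\ell_1+\frac12\ell_1^2+\ell_2)$. Since $n/j\in p\mathbb Z_p$ for $0<j<n$, we have $e^{\ell_0}\in1+p\mathbb Z_p[\omega]$. The coefficient of $\eta\omega^{n-1}$ in $\ell_2$ is divisible by $n$. Finally, $\int_A\eta\,\omega^{n-1}=\pm(n-1)!$. ∎

## 6. The case $n=2$

For $\tau$ in the Siegel space $\mathfrak H_3$, put
$$A_\tau=\mathbb C^3/(\tau\mathbb Z^3+\delta\mathbb Z^3),\qquad\delta=\operatorname{diag}(1,1,2).$$
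Let $x_i,y_i\in H^1(A_\tau,\mathbb Z)$ be dual to the lattice basis $\tau e_i,\delta e_i$. Up to sign, the polarization has class $\theta=\vartheta+2\omega$, where $\vartheta=x_1y_1+x_2y_2$ and $\omega=x_3y_3$. Set
$$b=x_1(y_1+x_2)+y_2y_1,\qquad\eta=x_1y_1x_2y_2 .$$
Then $\frac12(b+t\vartheta)^2=(1+t+t^2)\eta$. Let $\alpha$ be the Brauer class of $b\bmod2$.

**Lemma 7.** *For some $\tau$, the variety $A_\tau$ has Picard number one and $\alpha$ has index dividing $2$ over $K=\mathbb C(A_\tau)$.*

*Proof.* Put
$$u_1=x_1,\quad u_2=y_1+x_2,\quad u_3=u_1+u_2,\quad u_4=y_2,\quad u_5=y_1,\quad u_6=u_4+u_5 .$$
Let $f_i\in K^\times$ represent the restriction of $u_i$ to $H^1(K,\mathbb Z/2)$. Then $\alpha_K=(f_1,f_2)+(f_4,f_5)$. By Albert's theorem [KMRT, §16], its index divides $2$ if the form $\langle f_1,\dots,f_6\rangle$ is isotropic. We find a zero of this form using theta functions.

Write $u\in\{0,u_1,\dots,u_6\}$ modulo $2$ as $\sum_{l=1}^2(2c_lx_l+2d_ly_l)$, with $c_l,d_l\in\{0,\frac12\}$. For $j=0,1$, define
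$$\Theta_{u,j}(z)=\sum_{\nu\in\mathbb Z^3+(d_1,d_2,j/2)}\exp\big(\pi \mathrm i\,\nu^{\mathsf T}\tau\nu+2\pi \mathrm i\,\nu^{\mathsf T}(z+(c_1,c_2,0))\big).$$
These are two independent sections of $L\otimes P_u$. Here $L$ is the polarizing line bundle, and $P_u$ is the flat line bundle with monodromy $(-1)^u$. Both sections have parity $(-1)^{4c\cdot d}$. We may take $f_i=(\Theta_{u_i,0}/\Theta_{0,0})^2$.

Consider the equation
$$\sum_{i=1}^6\big(\lambda_i\Theta_{u_i,0}+\lambda_i'\Theta_{u_i,1}\big)^2=0\tag{5}$$
in twelve complex unknowns. Dividing by $\Theta_{0,0}^2$ shows that a nonzero solution makes $\langle f_1,\dots,f_6\rangle$ isotropic over $K$.

The left side of (5) is an even section of $L^2$. The standard theta basis of $H^0(L^2)$ is indexed by $(\mathbb Z/2)^2\times\mathbb Z/4$, and $z\mapsto-z$ acts on it by negating the index. So the even subspace has dimension $8+4=12$.

Thus (5) is a system of twelve homogeneous quadratic equations in twelve unknowns, with coefficients holomorphic in $\tau$. Its resultant $\operatorname{Res}(\tau)$ is holomorphic on $\mathfrak H_3$, and vanishes exactly when there is a nonzero solution.

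The resultant vanishes at block-diagonal $\tau\in\mathfrak H_2\times\mathfrak H_1$. There the six functions $\Theta_{u_i,0}^2$ are products of one common function of $z_3$ with second-order theta functions in two variables. The latter lie in a space of dimension $4$, so the six squares are linearly dependent. Since $\dim\mathfrak H_3=6$, the zero set of $\operatorname{Res}$ has dimension at least $5$.

Now fix a rational class $h\in H^2$ not proportional to $\theta$. If $h$ has type $(1,1)$, then $\theta^{-1}h$ is a non-scalar hermitian endomorphism. Its eigenspaces give a fixed nontrivial symplectic decomposition, which the complex structure must preserve. So the locus of such $\tau$ is empty, or is a copy of $\mathfrak H_2\times\mathfrak H_1$ or $\mathfrak H_1^3$. It has dimension at most $4$. Countably many such loci cannot cover the zero set of $\operatorname{Res}$. ∎

Take $X=A=A_\tau$ as in Lemma 7. By hard Lefschetz its Hodge ring is $\mathbb Q[\theta]$, so every admissible class has the form (4). By Lemma 6, $a_1+a_2$ is odd. The coefficient of $\eta\omega$ in $\frac12\ell_1^2$ is
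$$-(2a_1+a_2+a_1^2+2a_1a_2),$$
which is therefore odd. So Lemma 5 applies with $M=2$. This proves Theorem B(1) and (2) for $n=2$.

## 7. Odd prime powers

Let $n>1$ be a power of an odd prime $p$, and put $g=n+1$. Let $V$ be a rational vector space with basis $x_1,\dots,x_g$ and dual basis $x_i^*$. Put $y_1=x_1^*$, $y_g=x_g^*$, and $y_i=x_i^*/n$ for $1<i<g$. The $\mathrm{GL}(V)$-invariant element $\theta=\sum x_ix_i^*$ of $\bigwedge^2(V\oplus V^*)$ is
$$\theta=\vartheta+n\omega,\qquad\vartheta=x_1y_1+x_gy_g,\qquad\omega=\sum_{1<i<g}x_iy_i .$$
Set $b=x_1x_g+y_1y_g$ and $\eta=x_1x_gy_1y_g$. Then $\frac12(b+t\vartheta)^2=(1-t^2)\eta$.

**The variety.** For $N\ge1$, let
$$h_N=\sum_{j=1}^{g/2}p^{Nj}x_{2j-1}x_{2j}.$$
Let $A_+$ be a very general abelian variety with $H^1(A_+,\mathbb Z)=\langle x_i\rangle$ and polarization class $h_N$. Its Hodge group is the full symplectic group of $h_N$. Let $A_-$ be the abelian variety isogenous to the dual of $A_+$ with $H^1(A_-,\mathbb Z)=\langle y_i\rangle\subset V^*$.

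The Hodge classes of $A=A_+\times A_-$ are the invariants of that symplectic group in $\bigwedge(V\oplus V^*)$. In particular, $\theta$ is the class of a line bundle.

Choose a point $a_0\in A_+$ of order two. The involution $\iota(a,a')=(a+a_0,-a')$ acts freely. So $X=A/\iota$ is smooth and projective of dimension $n+1$. On cohomology, $\iota$ acts by $+1$ on $V$ and by $-1$ on $V^*$. Since $n$ is odd, the invariant class $b\bmod n$ descends to $X$. Let $\alpha$ be its Brauer class.

**The index.** We have
$$b+\theta\equiv(x_1-y_g)(x_g+y_1)\pmod n .$$
So $\alpha_A$ is split by a cyclic étale cover of degree $n$. The index of $\alpha$ thus divides $2n$. It is a power of $p$, so it divides $n$.

**The obstruction.** We claim that, for some $N$, no admissible class has $\varepsilon(\kappa)\in p\,(n-1)!\,\mathbb Z$. Lemma 5 then completes the proof of Theorem B(1) and (2).

Suppose instead that such a class exists for every $N$. These classes lie in the fixed lattice $e^{-b/n}H^*(A,\mathbb Z)$, so a subsequence converges $p$-adically. Its limit $\kappa$ is $\iota$-invariant and has $\kappa_0=n$. Also $e^{b/n}\kappa$ is $p$-integral, and
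$$\varepsilon(\kappa)\in p\,(n-1)!\,\mathbb Z_p.\tag{6}$$

*Reduction to $\mathrm{SL}(V)$-invariant classes.* Let $e_{ij}\in\mathfrak{gl}(V)$ be the elementary matrix sending $x_j$ to $x_i$. Let $i'$ denote the partner of $i$ in the pairs $\{1,2\},\{3,4\},\dots$.

Suppose $i<j$. If $j=i'$, then $e_{ij}$ kills $h_N$. Otherwise $e_{ij}\pm p^{Ns}e_{j'i'}$ kills $h_N$, for a sign and an integer $s>0$ independent of $N$. These elements kill all Hodge classes. Letting $N\to\infty$ gives
$$e_{ij}\kappa=0\qquad(i<j).$$

So $\kappa$ is a sum of highest weight vectors. The eigenvalues of $e_{11}-e_{gg}$ occurring in $\kappa$ are therefore nonnegative, and the component $\kappa^0$ of eigenvalue zero is $\mathrm{SL}(V)$-invariant.

The monomials in the $x_i,y_i$ are eigenvectors of $e_{11}-e_{gg}$. Both $b$ and the top-degree class have eigenvalue zero. Hence $e^{b/n}\kappa^0$ is $p$-integral, and $\varepsilon(\kappa^0)=\varepsilon(\kappa)$.

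*Removing the determinants.* Put $\mathbf x=x_1\cdots x_g$ and $\mathbf y=y_1\cdots y_g$. By Schur's lemma, the $\mathrm{SL}(V)$-invariants in $\bigwedge V\otimes\bigwedge V^*$ are spanned by $\mathbf x$, $\mathbf y$ and the powers of $\theta$. Write
$$\kappa^0=\kappa'+\gamma\mathbf x+\gamma'\mathbf y,$$
with $\kappa'$ of the form (4).

Grade monomials by the number of $x_i$ minus the number of $y_i$, counting only $1<i<g$. The classes $b$, $\theta$ and the top class have degree zero. The classes $\mathbf x$ and $\mathbf y$ have degrees $\pm(g-2)\ne0$. So the three summands of $e^{b/n}\kappa^0$ are separately $p$-integral.

Since $e^{b/n}\mathbf x=\mathbf x(1+y_1y_g/n)$, we get $\gamma\in n\mathbb Z_p$. Likewise $\gamma'\in n\mathbb Z_p$. The same grading gives
$$\varepsilon(\kappa^0)=\varepsilon(\kappa')\pm\Big(\big(\tfrac{n-1}2\big)!\Big)^2\gamma\gamma' .$$
As $n$ is a power of $p$, the binomial coefficient $\binom{n-1}{(n-1)/2}$ is prime to $p$. So the last term lies in $p\,(n-1)!\,\mathbb Z_p$, and $\kappa'$ also satisfies (6).

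*Conclusion.* Invariance under $\iota$ forces the coefficients of $\kappa'$ to satisfy $a_j=0$ for odd $j$. Lemma 6 gives $a_j\equiv1\pmod p$ for even $j<n$. Therefore, modulo $p$,
$$\ell_1\equiv\frac{b-\omega\vartheta}{1-\omega^2},\qquad\tfrac12\ell_1^2\equiv\frac{(1-\omega^2)\,\eta}{(1-\omega^2)^2}=\frac{\eta}{1-\omega^2}.$$
Since $n-1$ is even, the coefficient of $\eta\,\omega^{n-1}$ is $1$. By Lemma 6, $\varepsilon(\kappa')/(n-1)!$ is a $p$-adic unit. This contradicts (6). ∎

## 8. Proof of Theorem B(3)

Let $X$ be smooth and quasi-projective with $\dim X\le n$. Let $D$ be an unramified central simple algebra of degree $n$ over $\mathbb C(X)$. By purity for the Brauer group and Gabber's theorem [dJ], its class is the restriction of the class $\alpha$ of an Azumaya algebra on $X$.

There is an $\alpha$-twisted coherent sheaf of rank $n$. It has a finite resolution by twisted vector bundles. Let $\mathcal E_0$ and $\mathcal E_1$ be the sums of the even and odd terms, so that $\operatorname{rk}\mathcal E_0-\operatorname{rk}\mathcal E_1=n$.

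For large $j$, the ordinary vector bundle $\mathcal Hom(\mathcal E_1(-j),\mathcal E_0)$ is globally generated. In each fibre, the non-injective maps have codimension at least $n+1>\dim X$. So a general section is injective on every fibre. Its cokernel $\mathcal E$ is a twisted vector bundle of rank $n$, and $\mathcal End(\mathcal E)$ is an Azumaya algebra extending $D$. ∎

## References

- [AM] J. F. Adams, Z. Mahmud, *Maps between classifying spaces*, Invent. Math. 35 (1976).
- [AW1] B. Antieau, B. Williams, *Unramified division algebras do not always contain Azumaya maximal orders*, Invent. Math. 197 (2014).
- [AW2] B. Antieau, B. Williams, *Topology and purity for torsors*, Doc. Math. 20 (2015).
- [AFH] A. Asok, J. Fasel, M. J. Hopkins, *Obstructions to algebraizing topological vector bundles*, Forum Math. Sigma 7 (2019).
- [CTS] J.-L. Colliot-Thélène, J.-J. Sansuc, *Fibrés quadratiques et composantes connexes réelles*, Math. Ann. 244 (1979).
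- [dJ] A. J. de Jong, *A result of Gabber*, preprint.
- [EKM] R. Elman, N. Karpenko, A. Merkurjev, *The algebraic and geometric theory of quadratic forms*, AMS, 2008.
- [EKW] E. Elmanto, G. Kulkarni, M. Wendt, *$\mathbb A^1$-connected components of classifying spaces and purity for torsors*, arXiv:2104.06273.
- [FP] R. Fedorov, I. Panin, *A proof of the Grothendieck–Serre conjecture on principal bundles over regular local rings containing infinite fields*, Publ. Math. IHÉS 122 (2015).
- [Gu] N. Guo, *The Grothendieck–Serre conjecture over semilocal Dedekind rings*, Transform. Groups 27 (2022).
- [Ho] J. Hotchkiss, *Hodge theory of twisted derived categories and the period-index problem*, arXiv:2212.10638.
- [HP] J. Hotchkiss, A. Perry, *The period-index conjecture for abelian threefolds and Donaldson–Thomas theory*, arXiv:2405.03315.
- [HS] D. Huybrechts, P. Stellari, *Equivalences of twisted K3 surfaces*, Math. Ann. 332 (2005).
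- [Jo] J.-P. Jouanolou, *Une suite exacte de Mayer–Vietoris en K-théorie algébrique*, Lecture Notes in Math. 341 (1973).
- [KMRT] M.-A. Knus, A. Merkurjev, M. Rost, J.-P. Tignol, *The book of involutions*, AMS, 1998.
- [Pa] I. Panin, *Proof of the Grothendieck–Serre conjecture on principal bundles over regular local rings containing a field*, Izv. Math. 84 (2020).
- [To] B. Totaro, *The Chow ring of a classifying space*, Proc. Sympos. Pure Math. 67 (1999).
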